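\documentclass[preprint]{elsarticle}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newcommand\mc{\mathcal}
\newcommand\ve{\varepsilon}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\begin{frontmatter}

\title{Riemannian Manifolds with a Common Conjugate Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a compact two-point homogeneous space, conjugate points appear at the same distances along all geodesics.
We prove that if every geodesic of a complete Riemannian manifold has a conjugate point at distance $\ell$, then all geodesics are closed with period $2\ell$.
Nothing is assumed about curvature, multiplicities, or earlier conjugate points.
This gives topological spherical rank rigidity: a complete simply connected manifold of positive spherical rank has the integral cohomology ring of a compact rank one symmetric space.
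We obtain metric rigidity when $\sec\geq1$ and the diameter is at least $\pi/2$, and when the spherical rank is at least $n-2$.
Together with the recent metric Blaschke theorem, our result also characterizes compact rank one symmetric spaces by the constancy of the first conjugate distance.
\end{abstract}

\end{frontmatter}

\section{Introduction}

In a two-point homogeneous space, any unit tangent vector can be carried to any other by an isometry.
By the work of Wang and Tits, these spaces are the Euclidean spaces and the rank one symmetric spaces.
The compact ones are the spheres and the projective spaces, and we use the customary abbreviation CROSS for them.
Every geometric quantity attached to a unit vector is constant on such a space.
It is natural to ask how few of these quantities must be constant before the symmetry returns.

Osserman \cite{O} proposed the eigenvalues of the Jacobi operator $\mc{J}_X$.
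His conjecture was proved in all dimensions other than $16$ by Chi \cite{Ch} and Nikolayevsky \cite{Ni1,Ni2}.
Andreji\'c \cite{An} weakened the hypothesis by fixing only the number of distinct eigenvalues.
For two-root manifolds of dimension $n\equiv2\pmod4$, his formulas show that the multiple eigenvalue is constant and that its eigenspace is parallel along geodesics.

A constant eigenvalue with a parallel eigenvector along each geodesic is exactly the hypothesis of rank rigidity.
For the eigenvalue $0$ in nonpositive curvature we have the theorem of Ballmann \cite{Ba} and Burns and Spatzier \cite{BS}.
For the eigenvalue $-1$ on closed manifolds we have the theorems of Hamenst\"adt \cite{Ha} when $\sec\leq-1$, and of Connell, Nguyen, and Spatzier \cite{CNS} when $-1\leq\sec\leq-1/4$.

We are concerned with the eigenvalue $1$.
A manifold has \emph{spherical rank at least $k$} if every unit speed geodesic $\gamma$ carries $k$ orthonormal parallel fields $E$ with $\mc{J}_{\gamma'}(E)=E$.
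When $\sec\leq1$ or $\sec\geq1$, this equation simply says that $\sec(\gamma',E)=1$.
Shankar, Spatzier, and Wilking \cite{SSW} proved that a complete simply connected manifold with $\sec\leq1$ and positive spherical rank is a CROSS.

Much less is known for $\sec\geq1$.
Schmidt, Shankar, and Spatzier \cite{SSS} conjectured rigidity for spherical rank at least $n-2$, and proved it in odd dimensions and under various additional hypotheses.
Lin \cite{Li} settled dimension three without curvature bounds.
For small rank in higher dimensions, we know of no earlier topological restriction beyond those that come from positive curvature.
The Jacobi field $\sin(t)E(t)$ produces a conjugate point at distance $\pi$, but without the upper bound this need not be the first one, and its multiplicity may vary.

In this work we keep only that conjugate point.
We call $\ell>0$ a \emph{common conjugate distance} if $\gamma(\ell)$ is conjugate to $\gamma(0)$ along every unit speed geodesic $\gamma$.
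Our main result is that all geodesics are then closed with period $2\ell$ (Theorem \ref{main}).
It follows, in every dimension and without curvature bounds, that a complete simply connected manifold of positive spherical rank has the integral cohomology ring of a CROSS (Theorem \ref{top}).

There are three metric consequences.
If the first conjugate distance is constant, then the universal cover is a Blaschke manifold, and hence a CROSS by the recent preprint \cite{OA} (Theorem \ref{first}).
This is a curvature-free form of \cite{SSW}, and it is our only use of \cite{OA}.
For $\sec\geq1$ and positive spherical rank, we prove rigidity whenever the universal cover has diameter at least $\pi/2$, which includes the spherical counterpart of \cite{CNS} (Theorem \ref{lower}).
Finally, we prove the conjecture of \cite{SSS} in all dimensions and without its curvature assumption (Theorem \ref{simple}).
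We do not settle metric rigidity for $\sec\geq1$ in full, since the case of diameter less than $\pi/2$ remains.

The starting point of the proof is classical.
Allamigeon \cite{Al} and Warner \cite{Wa} applied the constant rank theorem to a first conjugate locus of constant multiplicity, and great sphere fibrations are familiar from Blaschke manifolds \cite[Chapter 5]{Be}.
Our Section \ref{circles} is modelled on the linearity of fibres of degenerate Gauss maps and on the completeness of nullity leaves \cite{Fe,Ma}.
The remaining difficulty is that the multiplicity of a smooth metric can take different values on different open sets, and we overcome it in Section \ref{closed}.

\section{Preliminaries}

Throughout, $(M,g)$ is a smooth, connected, complete Riemannian manifold of dimension $n\geq2$, and geodesics have unit speed.
We use the conventions $\mc{R}(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, $R(X,Y,Z,W)=g(\mc{R}(X,Y)Z,W)$, and $\mc{J}_X(Y)=\mc{R}(Y,X)X$.
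For $X$ in the unit tangent bundle $SM$, let $\gamma_X$ be the geodesic with $\gamma_X'(0)=X$.
The geodesic flow $\varphi_t(X)=\gamma_X'(t)$ satisfies
\begin{equation}\label{rev}
\varphi_t(-X)=-\varphi_{-t}(X).
\end{equation}

For $Y\perp X$, let $J_Y$ be the Jacobi field along $\gamma_X$ with $J_Y(0)=0$ and $J_Y'(0)=Y$.
Having fixed $\ell>0$, we define
\begin{equation*}
\mc{K}_\pm(X)=\{Y\in X^\perp : J_Y(\pm\ell)=0\},\qquad m_\pm(X)=\dim\mc{K}_\pm(X).
\end{equation*}
The functions $m_\pm$ are upper semicontinuous, and $m_-(X)=m_+(-X)$.
The number $\ell$ is a common conjugate distance exactly when $m_+\geq1$ on $SM$.
This property, like the spherical rank, passes to Riemannian covers.

The index of a geodesic segment with fixed endpoints is the number of its interior conjugate points, counted with multiplicity.
The index is lower semicontinuous, while the sum of index and nullity is upper semicontinuous.
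Suppose that $\varphi_L=\id$ for some $L>0$.
Differentiating this identity shows that all normal Jacobi fields are $L$-periodic.
Every segment of length $L$ then has nullity $n-1$.
Since $SM$ is connected, we obtain
\begin{equation}\label{index}
\varphi_L=\id\quad\Longrightarrow\quad\text{all geodesic segments of length $L$ have the same index.}
\end{equation}

We need two classical results.
The first is the Bott--Samelson theorem, in the form due to B\'erard-Bergery and McCleary (see \cite[Chapter 7]{Be}, \cite{Mc}, and \cite{FLS}).

\begin{theorem}\label{bott}
If $M$ is simply connected and $\varphi_L=\id$ for some $L>0$, then $M$ has the integral cohomology ring of a simply connected CROSS.
\end{theorem}

The second is due to Allamigeon and Warner (see \cite[Chapter 5]{Be}).

\begin{theorem}\label{aw}
Let $M$ be simply connected and let $p\in M$.
If the first conjugate point occurs at the same distance $\ell$ and with the same multiplicity along all geodesics from $p$, then all these geodesics are minimizing on $[0,\ell]$.
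\end{theorem}

\section{Conjugate great circles}\label{circles}

In this section we fix one of the two signs and write $\varphi=\varphi_{\pm\ell}$, $\mc{K}=\mc{K}_\pm$, and $m=m_\pm$.
We extend $\varphi$ to nonzero vectors by $\varphi(cX)=c\varphi(X)$ for $c>0$.
It is essential to let both ends of a geodesic move, so we consider the map
\begin{equation*}
F\colon TM\setminus0\to M\times M,\qquad F(V)=(p,q)\quad\text{for }V\in T_pM,\ \varphi(V)\in T_qM.
\end{equation*}
The kernel of $dF$ at a unit vector $X\in T_pM$ is tangent to $T_pM$ and equals $\Span\{X\}\oplus\mc{K}(X)$.

Let $\mc{U}\subseteq SM$ be an open set on which $m$ has a constant value $j\geq1$, and let $X\in\mc{U}$.
By the constant rank theorem, $F$ maps a neighbourhood of $X$ in $TM$ submersively onto a submanifold $\Gamma\subset M\times M$ of codimension $j+1$.
All our geodesic segments have the same length, so the first variation formula shows that
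\begin{equation*}
\iota(V)=(-V,\varphi(V))\in T_{F(V)}(M\times M)
\end{equation*}
is orthogonal to the image of $dF_V$.
Hence $\iota$ maps this neighbourhood into the normal bundle of $\Gamma$.
It is an immersion because of its first component, and both manifolds have dimension $2n$.
Therefore $\iota$ is a local diffeomorphism into the normal bundle.

It follows that $\iota$ identifies the fibre of $F$ near $X$ with an open subset of a single normal space of $\Gamma$.
This normal space is a linear subspace of $T_pM\oplus T_qM$.
Its projection to $T_pM$ is injective on an open subset, so it is the graph of a linear map.
The fibre is thus open in a linear subspace of $T_pM$, which must be its tangent space $\Ker dF_X$.
We have proved that
\begin{equation}\label{linear}
\text{near $X\in\mc{U}$, the fibre of $F$ is $\Span\{X\}\oplus\mc{K}(X)$, and $\varphi$ is linear on it.}
\end{equation}
In particular, the subspace $\Span\{Z\}\oplus\mc{K}(Z)$ is the same for all unit vectors $Z$ of this fibre near $X$.

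Take a unit vector $Y\in\mc{K}(X)$ and consider the great circle
\begin{equation}\label{circle}
X(s)=X\cos s+Y\sin s.
\end{equation}
Suppose that $X(s)\in\mc{U}$ for $0\leq s<s_0$, where $0<s_0<\infty$.
The set of $s\in[0,s_0)$ with $X'(s)\in\mc{K}(X(s))$ is closed and contains $0$.
It is also open by \eqref{linear}, so it is the whole interval.
Thus $F(X(s))$ is constant, and \eqref{linear} shows that $f(s)=\varphi(X(s))$ satisfies $f''=-f$ in a fixed tangent space.
By continuity, all this holds on $[0,s_0]$.

Although $X(s_0)$ may lie outside $\mc{U}$, the multiplicity cannot jump there.
To see this, extend $Y$ to a smooth unit section $Y(Z)\in\mc{K}(Z)$ for $Z\in SM$ near $X$, and put $G_s(Z)=Z\cos s+Y(Z)\sin s$.
For a fixed $s<s_0$ and all $Z$ sufficiently close to $X$, the arc from $Z$ to $G_s(Z)$ stays in $\mc{U}$.
Hence $F\circ G_s=F$ near $X$, and with $F$ restricted to $SM$ we have
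\begin{equation*}
dF_{X(s)}\circ(dG_s)_X=dF_X.
\end{equation*}
By continuity this identity holds for $s=s_0$ as well.
The rank of $dF$ at $X(s_0)$ is therefore at least its rank at $X$, which means $m(X(s_0))\leq j$.
Upper semicontinuity gives the opposite inequality, and we arrive at the following theorem.

\begin{theorem}\label{arc}
Let $m=j\geq1$ on an open set $\mc{U}\subseteq SM$, let $Y\in\mc{K}(X)$ be a unit vector, and suppose that the great circle \eqref{circle} lies in $\mc{U}$ for $0\leq s<s_0$.
Then for all $0\leq s\leq s_0$ we have $m(X(s))=j$ and $X'(s)\in\mc{K}(X(s))$.
Moreover, the vectors $f(s)=\varphi(X(s))$ lie in one tangent space and satisfy $f''=-f$.
\end{theorem}

\section{Closed geodesics}\label{closed}

Let $\ell$ be a common conjugate distance.
We want to show that $\varphi_\ell=\varphi_{-\ell}$ on $SM$, and for this purpose we introduce
\begin{equation*}
\mc{C}=\{X\in SM : \varphi_\ell(X)=\varphi_{-\ell}(X)\ \text{ and }\ (d\varphi_\ell)_X=(d\varphi_{-\ell})_X\}.
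\end{equation*}
The set $\mc{C}$ is closed, and it is invariant under $X\mapsto-X$ by \eqref{rev}.
It contains every open set on which $\varphi_\ell=\varphi_{-\ell}$.
At its points we have $\mc{K}_+=\mc{K}_-$.

Suppose that the open set $\mc{O}=SM\setminus\mc{C}$ is not empty.
Since $\mc{O}=-\mc{O}$, the functions $m_+$ and $m_-$ have the same minimum $j\geq1$ on $\mc{O}$.
The sets
\begin{equation*}
\mc{U}_\pm=\{X\in\mc{O} : m_\pm(X)=j\}
\end{equation*}
are nonempty, and they are open by upper semicontinuity.
Applying Theorem \ref{arc} at a first exit point, we see that
\begin{equation}\label{stay}
\text{a great circle tangent to $\mc{K}_\pm$ at a point of $\mc{U}_\pm$ stays in $\mc{U}_\pm$ until it meets $\mc{C}$.}
\end{equation}

Take any $X\in\mc{U}_+$, say $X\in T_pM$, and a unit vector $Y\in\mc{K}_+(X)$.
Let $X(s)$ be given by \eqref{circle}, and put $f_\pm(s)=\varphi_{\pm\ell}(X(s))$.
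We shall prove that $f_+(0)=f_-(0)$.

Suppose first that $X(s)\in\mc{O}$ for $0\leq s<\pi$.
By \eqref{stay} and Theorem \ref{arc}, we have $f_+''=-f_+$ on $[0,\pi]$, so $f_+(\pi)=-f_+(0)$.
This means $\varphi_\ell(-X)=-\varphi_\ell(X)$, and \eqref{rev} gives $\varphi_{-\ell}(X)=\varphi_\ell(X)$.

Otherwise there is a first $s_0\in(0,\pi)$ with $X_0=X(s_0)\in\mc{C}$.
Now \eqref{stay} and Theorem \ref{arc} give $f_+''=-f_+$ on $[0,s_0]$, together with
\begin{equation}\label{end}
m_-(X_0)=m_+(X_0)=j,\qquad X'(s_0)\in\mc{K}_+(X_0)=\mc{K}_-(X_0).
\end{equation}
We have $m_-\leq j$ near $X_0$ and $m_-\geq j$ on $\mc{O}$.
Hence $X(s)\in\mc{U}_-$ for $s_1\leq s<s_0$, provided that $s_1\in(0,s_0)$ is close enough to $s_0$.
We claim that this part of the circle is tangent to $\mc{K}_-$.

For a unit vector $Z\in T_pM$, let $A_Z$ be the linear map on $T_pM$ that annihilates $Z$ and sends $W\perp Z$ to the value $J_W(-\ell)$ along $\gamma_Z$.
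The operators $A_Z^*A_Z$ are positive semidefinite, depend smoothly on $Z$, and have the kernels $\Span\{Z\}\oplus\mc{K}_-(Z)$.
By \eqref{end}, their $j+1$ smallest eigenvalues are separated from any others for $Z$ near $X_0$.
The corresponding orthogonal spectral projection $Q(Z)$ is therefore smooth on a full neighbourhood of $X_0$ in the unit sphere of $T_pM$.
We may assume that this neighbourhood contains $X([s_1,s_0])$.

Whenever $m_-(Z)=j$, the image of $Q(Z)$ is $\Span\{Z\}\oplus\mc{K}_-(Z)$.
Consequently, \eqref{linear} implies
\begin{equation}\label{dq}
dQ_Z(W)=0\qquad\text{for }Z\in\mc{U}_-,\ W\in\mc{K}_-(Z).
\end{equation}
Consider the vector $u(s)=(\id-Q(X(s)))X'(s)$, which is orthogonal to $X(s)$ and satisfies $X'(s)-u(s)\in\mc{K}_-(X(s))$.
Since $X''=-X$ lies in the image of $Q$, the formula \eqref{dq} yields
\begin{equation*}
u'=-\big(dQ_{X(s)}(X')\big)X'=-\big(dQ_{X(s)}(u)\big)X'.
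\end{equation*}
This is a linear differential equation for $u$ whose coefficients are continuous on the closed interval $[s_1,s_0]$.
We have $u(s_0)=0$ by \eqref{end}, so $u$ vanishes identically, which proves the claim.

We can now apply \eqref{stay} and Theorem \ref{arc} with the minus sign, starting from $X(s_1)$ and moving in both directions.
As $X([0,s_0))\subset\mc{O}$, we conclude that $f_-$ takes values in one tangent space and satisfies $f_-''=-f_-$ on all of $[0,s_0]$.
Because $X_0\in\mc{C}$, the curves $f_+$ and $f_-$ have the same value and the same derivative at $s_0$.
They solve the same equation, so they coincide, and again $f_+(0)=f_-(0)$.

Thus $\varphi_\ell=\varphi_{-\ell}$ on the nonempty open set $\mc{U}_+$.
This gives $\mc{U}_+\subseteq\mc{C}$, contrary to $\mc{U}_+\subseteq\mc{O}$.
Hence $\mc{O}$ is empty and $\varphi_{2\ell}=\id$.
No geodesic is then minimizing beyond the distance $\ell$, and our main theorem follows.

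\begin{theorem}\label{main}
If every geodesic of a complete connected Riemannian manifold has a conjugate point at distance $\ell$, then all its geodesics are closed with period $2\ell$.
In particular, the manifold is compact and its diameter is at most $\ell$.
\end{theorem}

The round sphere shows that $2\ell$ cannot be replaced by $\ell$.
Conversely, we saw before \eqref{index} that a common period is a common conjugate distance.
Periodic geodesic flows are therefore characterized by the existence of a common conjugate distance.

Let us apply Theorems \ref{main} and \ref{bott} to the universal cover.
In odd dimensions this cover is a homotopy sphere, and so a topological sphere.
Since positive spherical rank makes $\pi$ a common conjugate distance, we obtain the following theorem.

\begin{theorem}\label{top}
Let $M$ be a complete connected Riemannian manifold of positive spherical rank or, more generally, with a common conjugate distance.
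Then $M$ is compact, $\pi_1(M)$ is finite, and the universal cover has the integral cohomology ring of a CROSS.
In odd dimensions the universal cover is homeomorphic to a sphere.
\end{theorem}

Suppose next that $\ell$ is the \emph{first} conjugate distance along every geodesic.
A Jacobi field $J_Y$ vanishes at $2\ell$ by Theorem \ref{main}.
If it is nonzero, it cannot vanish in $(\ell,2\ell)$, since it would then have two zeros at a distance less than $\ell$.
The index of $\gamma_X$ on $[0,2\ell]$ is therefore $m_+(X)$, which is constant by \eqref{index}.

Theorem \ref{aw} now applies at each point of the universal cover.
Its injectivity radius and diameter are both equal to $\ell$, that is, it is a Blaschke manifold.
For $\sec\leq1$ and $\ell=\pi$, this conclusion was reached in \cite{SSW} by Morse theory.
The metric Blaschke theorem \cite{OA} states that a closed connected Riemannian manifold whose injectivity radius equals its diameter is a CROSS, with a suitably scaled standard metric.

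\begin{theorem}\label{first}
If the first conjugate point occurs at the same finite distance along all geodesics of a complete connected Riemannian manifold, then its universal cover is a Blaschke manifold.
Consequently, by \cite{OA}, the universal cover is isometric to a CROSS.
\end{theorem}

\section{Lower curvature bound}

Let $M$ be simply connected, with $\sec\geq1$ and positive spherical rank.
It has constant curvature $1$ for $n=2$, and also for $n=3$ by \cite{SSS}, so we assume $n\geq4$.

Suppose that $M$ is homeomorphic to a sphere.
Radeschi and Wilking \cite{RW} proved that if all geodesics of a topological sphere of dimension $n\geq4$ are closed, then they have the same least period $L$.
By Theorem \ref{main} this applies to $M$, and $L\leq2\pi$.
The Jacobi field $\sin(t)E(t)$ must vanish at $L$, so $L=\pi$ or $L=2\pi$.

We recall the standard computation of the common index $d$ in \eqref{index}.
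Any periodic normal field along a closed geodesic is the sum of a periodic Jacobi field and a field that vanishes at the base point.
The first summand lies in the null space of the index form, so the periodic index equals the index with fixed endpoints.

The energy on the free loop space $\Lambda M$ is a Morse--Bott function.
Its nonconstant critical manifolds are copies of $SM$, one for each of the lengths $L,2L,\dots$.
The first has index $d$, while the others have index at least $d+n-1\geq d+2$.
Hence $H_*(\Lambda M,M;\mathbb{Z}_2)$ is first nonzero in degree $d$.
For a homotopy sphere this degree is $n-1$, and therefore
\begin{equation}\label{d}
d=n-1.
\end{equation}

Let $L=2\pi$.
Along any geodesic $\gamma$, the index form $I$ on normal fields over $[0,2\pi]$ satisfies
\begin{equation*}
I(V,V)\leq I_1(V,V)=\int_0^{2\pi}\big(|V'|^2-|V|^2\big)\,dt.
\end{equation*}
Fix a parallel unit normal field $E_0$.
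Consider the $n$-dimensional space of fields $\sin(t/2)E+c\sin(t)E_0$, where $E$ is any parallel normal field and $c\in\mathbb{R}$.
On this space, $I_1$ is negative whenever $E\neq0$.
By \eqref{d} the form $I$ is not negative definite there, so it vanishes on $\sin(t)E_0$.
This forces $\sec(\gamma',E_0)=1$, and $M$ has constant curvature $1$.

Let $L=\pi$, so that $\diam M\leq\pi/2$.
If equality holds, then there is a closed geodesic $\gamma$ that is minimizing on both $[0,\pi/2]$ and $[\pi/2,\pi]$.
A nonzero field $J_Y$ along $\gamma$ vanishes at $0$ and at $\pi$, so its only possible zero in between is $\pi/2$.
By \eqref{d}, all the fields $J_Y$ vanish at $\pi/2$.
This is false for $\sin(t)E(t)$, and hence $\diam M<\pi/2$.

It remains to use diameter rigidity \cite{GS,GG,Wi}: a closed simply connected manifold with $\sec\geq1$ and diameter at least $\pi/2$ is homeomorphic to a sphere or isometric to a CROSS.
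The diameter condition holds when $1\leq\sec\leq4$, since the injectivity radius is then at least $\pi/2$ (see \cite{KS}).
Altogether, we have proved the following theorem.

\begin{theorem}\label{lower}
Let $M$ be a complete simply connected Riemannian manifold with $\sec\geq1$ and positive spherical rank.
If $\diam M\geq\pi/2$, and in particular if $\sec\leq4$, then $M$ is isometric to a CROSS.
If $M$ is homeomorphic to a sphere, which is automatic in odd dimensions, then it is the unit sphere unless $\diam M<\pi/2$ and all its geodesics have least period $\pi$.
\end{theorem}

\section{Simple root}

We now drop the curvature bound and assume that $M$ is simply connected, of dimension $n\geq4$, with spherical rank at least $n-2$.
It is compact by Theorem \ref{main}.
Let $R^1$ be the curvature tensor of constant curvature $1$, and for a skew-adjoint $P$ let
\begin{equation*}
R^P(X,Y,Z,W)=g(PX,Z)g(PY,W)-g(PY,Z)g(PX,W)+2g(PX,Y)g(PZ,W).
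\end{equation*}

We begin with an algebraic step known from \cite[Section 4]{An} and \cite{SSS2}.
At each point, the Jacobi operator $\mc{T}_X$ of $R-R^1$ is a symmetric matrix of quadratic forms in $X$, and its rank is at most one.
By unique factorization, either $\mc{T}_X=\ve\,PX\otimes PX$ with $P$ linear and $\ve=\pm1$, or $\mc{T}_X$ is a quadratic form times a constant matrix.
The identity $\mc{T}_X(X)=0$ makes $P$ skew-adjoint in the first case and gives $\mc{T}=0$ in the second.
Thus, for a unit vector $X$ and $Y\perp X$,
\begin{equation}\label{tensor}
R=R^1-\frac{\ve}{3}R^P,\qquad \mc{J}_X(Y)=Y+\ve\,g(Y,PX)PX.
\end{equation}
Here $P$ may be singular.
Where $P\neq0$, the sign $\ve$ is locally constant, and $P$ is unique up to sign and can locally be chosen smoothly.

Suppose first that $\rank P\leq2$ everywhere, and that $P$ is not identically zero.
On the open set where $P\neq0$, the distribution $\Ker P$ is the nullity of $R-R^1$, and it has the minimal dimension $n-2$.
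By \cite{Fe,Ma}, its leaves are complete and totally geodesic.
Moreover, the splitting tensor $C_X(Y)=-(\nabla_YX)^\perp$, which acts on the plane $(\Ker P)^\perp$, satisfies $C'=C^2+\id$ along the geodesics of a leaf.
A real eigenvalue would blow up in finite time, so $C_X$ has none for $0\neq X\in\Ker P$.
However, $C_X$ is linear in $X$ and $n-2\geq2$, so some such $C_X$ is self-adjoint.
This is a contradiction.

Unless $M$ is the unit sphere, there is therefore a point $p$ with $\rank P\geq4$.
Take a unit vector $X\in T_pM$ with $PX\neq0$, and write $X$ also for the velocity of $\gamma_X$.
We work on the maximal interval about $0$ on which $r=|PX|>0$.
There \eqref{tensor} and the rank assumption show that $\Span\{X,PX\}^\perp$ is parallel, and so is $N=PX/r$.
For parallel fields $E,F$ in $\Span\{X,N\}^\perp$ we put
\begin{equation*}
a=\frac{g(PE,F)}{r},\qquad b=\frac{g((\nabla_EP)X,F)}{r}.
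\end{equation*}

For any function $f$ with $f''=-f$, consider a variation through unit speed geodesics with parameter $s$ and variation field $fE$.
Differentiating $N=PX/r$ gives $g(\nabla_sN,F)=f'a+fb$.
Since $N$ is parallel along each geodesic of the variation, we have
\begin{equation*}
(f'a+fb)'=fR(X,E,N,F)=-\frac{\ve}{3}fr^2a.
\end{equation*}
The values of $f$ and $f'$ at a given time are arbitrary, and therefore
\begin{equation}\label{ode}
b=-a',\qquad a''+a=\frac{\ve}{3}r^2a.
\end{equation}
Using $b=-a'$ for both pairs $(E,F)$ and $(F,E)$, we find
\begin{equation*}
(\nabla_XR^P)(E,F,X,N)=2(r^2a)',\qquad
(\nabla_ER^P)(F,X,X,N)=(\nabla_FR^P)(X,E,X,N)=3r^2a'.
\end{equation*}
The second Bianchi identity thus reads $(r^2a)'+3r^2a'=0$, which implies that $ra^2$ is constant.

At $p$, the form $g(P\,\cdot\,,\cdot)$ has rank at least $2$ on the hyperplane $N^\perp$, and $X$ lies in the kernel of this restriction.
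Hence we can choose $E$ and $F$ with $a(0)=1$.
Let us write $r(0)^2=3c$ and $a'(0)=\sigma$.
Then \eqref{ode} becomes $a''+a=\ve c/a^3$, whose solution is given by
\begin{equation}\label{h}
a^2=h=(\cos t+\sigma\sin t)^2+\ve c\sin^2t,\qquad r=\frac{\sqrt{3c}}{h}.
\end{equation}
Since $h$ is bounded, $r$ stays away from zero, and our interval is all of $\mathbb{R}$.
In particular $h$ is everywhere positive, which forces $\ve=1$.

As a quadratic form in $(\cos t,\sin t)$, the function $h$ has determinant $c$, so $\min r\cdot\max r=3$.
Compactness of $M$ gives a uniform upper bound for $r$, and hence a uniform positive lower bound for $|PX|$ over all unit vectors $X\in T_pM$ with $PX\neq0$.
These vectors are dense in the unit sphere, so $P$ is invertible at $p$ and $n$ is even.
Along every geodesic from $p$ we have $r\neq0$ and $a\neq0$, which gives $\rank P\geq4$ at every point of $M$.
Therefore $P$ is invertible and $\ve=1$ everywhere, and in particular $\sec\geq1$.

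Since $\sigma=-r'(0)/(2r(0))$ and $N$ is parallel, we have $P^{-1}(\nabla_XP)X=-2\sigma X$.
A quadratic map that is everywhere proportional to $X$ equals $X$ times a linear form.
Thus $\sigma$ is linear in $X$.
It does not depend on the sign of $P$, so it is a smooth covector field on $M$.
As $n$ is even, Theorem \ref{top} gives $\chi(M)>0$, and $\sigma$ vanishes at some point $q$.

Along every geodesic from $q$, the formula \eqref{h} gives $h=\cos^2t+c\sin^2t$, where $c>0$ may depend on the geodesic.
The field $yN$ is a Jacobi field when $y''+(1+3c/h^2)y=0$.
Direct substitution shows that the solution with $y(0)=0$ and $y'(0)=1$ is
\begin{equation*}
y=\frac{\sin t\cos t}{\sqrt{h}}.
\end{equation*}
The normal Jacobi fields orthogonal to $N$ that vanish at $0$ are the fields $\sin(t)E$.
Hence every geodesic from $q$ has its first conjugate point at $\pi/2$, with multiplicity one.

Theorem \ref{aw} yields $\diam M\geq\pi/2$, so $M$ is a CROSS by Theorem \ref{lower}.
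The multiplicities in \eqref{tensor} identify it as a complex projective space.
Together with the three-dimensional case \cite{Li}, this proves our last theorem.

\begin{theorem}\label{simple}
A complete simply connected Riemannian manifold of dimension $n\geq3$ with spherical rank at least $n-2$ is isometric to the unit sphere or to a complex projective space with $1\leq\sec\leq4$.
\end{theorem}

By Theorem \ref{lower}, full spherical rank rigidity for $\sec\geq1$ is now equivalent to the estimate $\diam M\geq\pi/2$ for simply connected $M$.
Any counterexample must have spherical rank less than $n-2$, a periodic geodesic flow, and the integral cohomology ring of a CROSS.
We leave open whether such a manifold exists.

\end{document}
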